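\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bq}{\mathbf q}
\newcommand{\bb}{\mathbf b}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\ep}{\varepsilon}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
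\newtheorem{prop}[theo]{Proposition}

\title[Pearcey universality with external source]{Random matrices with
external source and general potential: universality of the Pearcey double
scaling limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the ensemble $Z_n^{-1}e^{-n\Tr(V(M)-AM)}dM$ of $n\times n$ Hermitian
matrices near a point where the limiting eigenvalue density vanishes like a
cube root. We prove that the double scaling limit of the correlation kernel is
the Pearcey kernel, with a parameter determined by the limiting density. The
potential need not be even, convex or polynomial, the source may have any number
of distinct eigenvalues, and no regularity of the density is required away from
the cusp. The proof uses the differential equation of the multiple orthogonal
polynomials. A variance bound that holds for every potential shows that its
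coefficient is a diagonal matrix plus a matrix of bounded trace norm, and this
reduces the problem to a local $3\times3$ system.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

\subsection{The random matrix model}
The Hermitian matrix model with potential $V$ and external source $A=A^*$ is
the probability measure
\begin{equation}\label{model}
 \frac1{Z_n}e^{-n\Tr(V(M)-AM)}\,dM
\end{equation}
on $n\times n$ Hermitian matrices. We fix a constant $C_0$, and assume
throughout that $V\in C^5(\R)$ and
\begin{equation}\label{adm}
 V(x)\ge \frac{x^2}{C_0}-C_0,\qquad
 |V^{(k)}(x)|\le C_0(1+|x|)^{C_0}\quad(0\le k\le5),\qquad \|A\|\le C_0 .
\end{equation}
This allows every polynomial of even degree at least two with positive leading
coefficient.

Let $\nu_A$ be the normalized eigenvalue counting measure of $A$. If
$\nu_A\to\nu$ as $n\to\infty$, the mean eigenvalue distribution of $M$ tends to
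a compactly supported measure $\mu_{V,\nu}$. Such limits were obtained by large
deviation methods in \cite{Gu,GZ}. Proposition \ref{rate} below gives the
version with a rate that we need.

\subsection{Correlation kernel}
The eigenvalues of $M$ form a determinantal process \cite{BK1,ZJ}. Let $\cW$ be
spanned by the $n$ functions $y^le^{-n(V(y)-ay)}$, where $a$ is an eigenvalue of
$A$ and $l\ge0$ is less than its multiplicity. We use the correlation kernel
$K_n(x,y)$ that is a polynomial of degree less than $n$ in $x$, belongs to $\cW$
as a function of $y$, and reproduces polynomials of degree less than $n$. It
depends continuously on $A$.

The Pearcey kernel with parameter $b\in\R$ is
\begin{equation}\label{Kcusp}
 K^{cusp}(x,y;b)=\frac{p(x)q''(y)-p'(x)q'(y)+p''(x)q(y)-bp(x)q(y)}{x-y},
\end{equation}
where
\[
 p(x)=\frac1{2\pi}\int_\R e^{-\frac14s^4-\frac b2s^2+isx}\,ds,\qquad
 q(y)=\frac1{2\pi}\int_\Sigma e^{\frac14t^4+\frac b2t^2+ity}\,dt .
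\]
Here $\Sigma$ comes in to $0$ along the rays $\arg t=\pi/4,\,-3\pi/4$ and leaves
along the rays $\arg t=-\pi/4,\,3\pi/4$.

\subsection{Earlier results}
Br\'ezin and Hikami \cite{BH} found \eqref{Kcusp} for $V(x)=x^2/2$ and a source
with eigenvalues $\pm a$ of equal multiplicity. The double scaling limit
$a=1+b/(2\sqrt n)$ was proved by Tracy and Widom \cite{TW}, and by Bleher and
Kuijlaars \cite[Theorem 1.1]{BK3}, who pointed to general $V$ as the motivation
for their Riemann--Hilbert method. Other sources with Gaussian $V$ are treated
in \cite{AOvM,CP}. Cusp universality is known for Wigner-type matrices
\cite{EKS} and for matrices with decaying correlations \cite{EHR}.

Less is known for \eqref{model} with non-Gaussian $V$. Bleher, Delvaux and
Kuijlaars \cite{BDK} analyzed the non-critical cases for even polynomials and
the symmetric source $\pm a$, and predicted a Pearcey transition.
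Mart\'{\i}nez-Finkelshtein and Silva \cite{MS} classified the singularities of
the density for polynomial $V$ and a source with two eigenvalues. The result
closest to ours is due to Wang and Xu \cite{WX}. They proved the Pearcey limit
for $V(x)=x^4/4-tx^2/2$ and the symmetric source $\pm a$. They expect it for
general even $V$, and note that their method does not extend directly to
non-even $V$ or to unequal multiplicities. (They also treat a factor
$|\det M|^\alpha$ and a multicritical point, which we do not.)

\subsection{Double scaling limit}
Let $(V_n,A_n)$ satisfy \eqref{adm}, with $n\to\infty$ along any sequence, and
put $\mu_n=\mu_{V_n,\nu_{A_n}}$. Our hypotheses concern one point $x_*\in\R$.
\begin{itemize}
\item[(H1)] On a fixed disk around $x_*$ the $V_n$ are analytic and converge
uniformly to a function $V$.
\item[(H2)] The $\mu_n$ converge weakly to a measure $\mu$ that has a density
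$\rho$ near $x_*$, and for some $\gamma>0$,
\[
 \rho(x)=\frac{\sqrt3}{2\pi}\gamma^{4/3}|x-x_*|^{1/3}(1+o(1))
 \qquad\text{as }x\to x_* .
\]
\item[(H3)] For large $n$ the spectrum of $A_n$ stays a fixed positive distance
away from
\[
 \xi_*=V'(x_*)-\int\frac{d\mu(x)}{x_*-x}.
\]
\end{itemize}
We will see that on a small fixed interval $I$ around $x_*$ the measure $\mu_n$
has a continuous density for large $n$. Let $l_n$ be the length of the subset of
$I$ where this density vanishes, and let $m_n$ be its minimum on $I$. At most
one of these numbers is non-zero. With the normalization of \cite{EKS}, put
\begin{equation}\label{bn}
 b_n=\sqrt n\,\Big[3\Big(\frac{\gamma l_n}4\Big)^{2/3}
 -\Big(\frac{\pi m_n}\gamma\Big)^2\Big].
\end{equation}

\begin{theo}\label{main}
Assume {\rm(H1)--(H3)} and $b_n\to b\in\R$. There are real numbers $x_n\to x_*$
and $\alpha_n\to\xi_*$ such that the equivalent kernel
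\[
 \widehat K_n(x,y)=e^{-n(V_n(x)-\alpha_nx)}K_n(x,y)e^{n(V_n(y)-\alpha_ny)}
\]
satisfies
\begin{equation}\label{limit}
 \lim_{n\to\infty}\frac1{\gamma n^{3/4}}\widehat K_n
 \Big(x_n+\frac x{\gamma n^{3/4}},\,x_n+\frac y{\gamma n^{3/4}}\Big)
 =K^{cusp}(x,y;b)
\end{equation}
uniformly for $x,y$ in compact subsets of $\R$. In addition:
\begin{itemize}
\item[(a)] If each $A_n$ has at most two distinct eigenvalues, then {\rm(H3)}
follows from {\rm(H1)} and {\rm(H2)}.
\item[(b)] If $V_n$ is even, $\nu_{A_n}$ is symmetric and $x_*=0$, then
$x_n=\alpha_n=0$.
\end{itemize}
\end{theo}

Uniform convergence of kernels implies convergence of Fredholm determinants,
which gives the following.

\begin{cor}
Under the same assumptions, the probability that $M$ has no eigenvalue in
$x_n+\gamma^{-1}n^{-3/4}[c,d]$ tends to $\det(1-K^{cusp})_{L^2(c,d)}$.
\end{cor}

If $\mu_n=\mu$ for all $n$, then $b=0$. Theorem 1.1 of \cite{BK3} is the case
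$V_n=x^2/2$, $\nu_{A_n}=\frac12(\delta_a+\delta_{-a})$; see the end of Section
\ref{secproof}. Hypothesis (H3) cannot be dropped in general, since already for
Gaussian $V$ finitely many eigenvalues of $A_n$ at $\xi_*$ change the limit
\cite{ADvMV}.

The center $x_n$ is defined in \eqref{defxn} from the spectral curve at finite
$n$. We show that it is within $O(n^{-1/2-1/300})$ of the corresponding point
for $\mu_n$. Outside the symmetric case we do not prove that the difference is
$o(n^{-3/4})$, which is what one would need to center \eqref{limit} at the
latter point.

\subsection{Method of proof}
We do not construct a global parametrix. Sections \ref{secmop} and \ref{secvar}
give bounds for multiple orthogonal polynomials that hold for all $V$ and $A$.
In Section \ref{secode} they are applied to a differential equation of size
$n+1$. Its spectral curve is analyzed in Section \ref{seccurve}. In Section
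\ref{seclocal} the equation is reduced to the Pearcey equation, and the relevant
solutions are selected by a positivity property. Section \ref{secproof}
identifies the parameter $b$. This needs a global law with error
$o(n^{-1/2})$, which is proved in the appendix.

The differential equation is a version of the ladder relations of \cite{CI}.
The finite $n$ spectral curve was used in \cite{MS} for two source eigenvalues,
under a boundedness assumption on zeros. Its relation to mixed traces was found
for the two-matrix model by Berg\`ere and Eynard \cite{BE1}.

We write $\eta=\Im z$ for $z$ in the upper half-plane $\C_+$. The positive
constants $C,c$ do not depend on the size of the matrices.

\section{Multiple orthogonal polynomials}\label{secmop}

In Sections \ref{secmop}--\ref{seclocal} the source has simple eigenvalues
$a_1,\dots,a_n$. Until Section \ref{seccurve} we omit the index $n$ from
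$V_n,A_n,K_n$.

\subsection{Definitions}
For a list $\bb$ of $m$ real numbers, let $\cW_\bb$ be the space $\cW$ built
from $\diag(\bb)$. It is a Chebyshev space: a non-zero element has at most $m-1$
real zeros, and a non-zero polynomial orthogonal to it changes sign at least $m$
times. Let $\E_\bb$ refer to $m\times m$ matrices with weight
$e^{-n\Tr(V(M)-\diag(\bb)M)}$. By \cite{BK1,DF},
\[
 P_\bb(z)=\E_\bb\det(z-M)
\]
is the unique monic polynomial of degree $m$ orthogonal to $\cW_\bb$, and
\[
 Q_\bb(z)=\E_\bb\det(z-M)^{-1}=\int\frac{q_\bb(x)}{z-x}\,dx,
\]
where $q_\bb\in\cW_\bb$ is determined by $\int x^lq_\bb=\delta_{l,m-1}$ for
$0\le l<m$.

Let $P_0,q_0,Q_0$ correspond to $(a_1,\dots,a_n)$. For $1\le j\le n$, let $P_j$
correspond to this list with $a_j$ removed, and $q_j,Q_j$ to the list with $a_j$
repeated. Put
\[
 w_j(x)=e^{-n(V(x)-a_jx)},\qquad h_j=\int P_jw_j,\qquad
 c_j=\frac1{h_j}\int xP_0w_j .
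\]
For distinct $b_k$, the integral $\int P_\bb e^{-n(V-sx)}dx$ is the quotient of
the moment determinants of $(\bb,s)$ and $\bb$. By the Andr\'eief and
Harish-Chandra--Itzykson--Zuber (HCIZ) formulas, it is $\prod_k(s-b_k)$ times a
smooth positive function of $s$. So $h_j$ and $\int xP_0w_j$ both have the sign
of $\prod_{k\ne j}(a_j-a_k)$, and $c_j>0$.

Define a column vector and two row vectors by
\begin{gather*}
 \bP=(P_0,\sqrt{c_1}P_1,\dots,\sqrt{c_n}P_n)^t,\qquad
 \bq=(q_0,-\sqrt{c_1}q_1,\dots,-\sqrt{c_n}q_n),\\
 \bQ(z)=\int\frac{\bq(x)}{z-x}\,dx .
\end{gather*}
Let $\cP$ be the space of polynomials of degree less than $n$, and $\Pi$ the
projection onto $\cP$ with kernel $K$. Then
\begin{equation}\label{CD}
 K(x,y)=\sum_{j=1}^n\frac{P_j(x)w_j(y)}{h_j},\qquad
 q_0=\sum_{j=1}^n\frac{w_j}{h_j},\qquad (x-y)K(x,y)=\bq(y)\bP(x).
\end{equation}
The last identity is the Christoffel--Darboux formula \cite{DK}. It follows from
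$xP_j=P_0+\Pi(xP_j)$ and $yw_j=c_jh_jq_j+\Pi^t(yw_j)$. Since $\Pi1=1$, we get
\begin{equation}\label{defE}
 E(x,z):=\bQ(z)\bP(x)=1+(x-z)v_z(x),\qquad v_z=\Pi\frac1{z-\cdot}\,.
\end{equation}
In particular $\bQ(z)\bP(z)=1$. The operator
$\cR_zf=\Pi\big(f/(z-\cdot)\big)$ on $\cP$ is given by
\begin{equation}\label{defR}
 (\cR_zf)(x)=f(z)v_z(x)-\frac{f(z)-f(x)}{z-x}
 =\frac{f(z)E(x,z)-f(x)}{x-z}.
\end{equation}

\subsection{Zeros and tails}
The Cauchy transform $m(z)=\int(z-x)^{-1}d\sigma(x)$ of a probability measure
satisfies
\begin{equation}\label{cauchy}
 |m(z)|\le1/\eta,\qquad |m'(z)|\le|m(z)|/\eta .
\end{equation}
The next lemma uses standard counting of sign changes; compare \cite{HVA}.

\begin{lem}\label{zeros}
{\rm(a)} On $\C_+$ the functions $P_j,Q_j$, $0\le j\le n$, have no zeros, and
\[
 \Im(P_j'/P_j)\le0,\qquad \Im(Q_j'/Q_j)\ge-1/\eta .
\]
{\rm(b)} For $j\ge1$, both $P_j/P_0$ and $Q_j/Q_0$ are Cauchy transforms of
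probability measures.
\end{lem}

\begin{proof}
(a) $P_\bb$ has $m$ sign changes, so its zeros are real and simple. The function
$q_\bb$ has exactly $m-1$ sign changes. If $\chi$ is the monic polynomial with
these zeros, then $\chi q_\bb$ is a probability density with Cauchy transform
$\chi Q_\bb$. Now use \eqref{cauchy}.

(b) Let $t\in\R$. The polynomial $P_j-tP_0$ has at least $n-1$ sign changes, so
it has only real zeros. If $Q_j(z)=tQ_0(z)$ for some $z\in\C_+$, then
$(q_j-tq_0)(x)/|z-x|^2$ is orthogonal to all polynomials of degree at most $n$.
It then has $n+1$ sign changes, which is impossible. Thus both quotients omit
real values on $\C_+$. They are asymptotic to $1/z$ as $z\to i\infty$, and
Nevanlinna's representation gives the claim.
\end{proof}

\begin{lem}\label{tails}
There is $R$ such that for $|x|\ge R$ and $0\le j\le n$,
\[
 K(x,x)+|q_j(x)|\le e^{-cnx^2},\qquad |P_j(x)|\le(C|x|)^n .
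\]
\end{lem}

\begin{proof}
Take one of the lists $\bb$ above. Condition on all eigenvalues but one, and let
$\chi$ be the monic polynomial vanishing at them. The logarithmic derivative of
the HCIZ integral in any eigenvalue is bounded by $nC_0$. So the conditional
density $\omega$ of the last eigenvalue satisfies
\[
 \omega(x)\le e^{-nV(x)+Cn(1+|x|)}\chi(x)^2/\|\chi\|^2,
\]
with the norm of $L^2[0,1]$. Expansion in Legendre polynomials gives
$\|\chi\|\ge C^{-n}$ and $|\chi(x)|\le(C+C|x|)^n\|\chi\|$. The one-point function
is $m\E_\bb\,\omega(x)$, and partial fractions give
$q_\bb(x)=m\E_\bb[\omega(x)/\chi(x)]$. Both therefore have the stated tails.
Finally $|P_\bb(x)|\le\E_\bb(|x|+\|M\|)^m$.
\end{proof}

\section{A variance bound}\label{secvar}

The covariance formula below is of the determinantal type found in
\cite{ASW,BE2}. What matters here is the inequality it implies, which does not
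involve $V$ or $A$.

\begin{lem}\label{var}
For $z\in\C_+$ we have $\Var\Tr(z-M)^{-1}\le1/(4\eta^2)$.
\end{lem}

\begin{proof}
Put $s(z)=\E\Tr(z-M)^{-1}=\Tr\cR_z$. By \eqref{defR}, $\cR_z$ is a rank one
operator minus an operator that lowers degrees. Hence $s(z)=v_z(z)$ and
\[
 \Tr\cR_z\cR_w=v_z(w)v_w(z)-\frac{v_z(w)-s(z)}{w-z}-\frac{v_w(z)-s(w)}{z-w}.
\]
Since the process is determinantal, the bilinear covariance of $\Tr(z-M)^{-1}$
and $\Tr(w-M)^{-1}$ is
\[
 \frac{s(z)-s(w)}{w-z}-\Tr\cR_z\cR_w=\frac{E(z,w)E(w,z)-1}{(z-w)^2}.
\]
For $w=\bar z$ this is $(1-|E(z,\bar z)|^2)/(4\eta^2)$.
\end{proof}

We recall the Helffer--Sj\"ostrand formula. If $f\in C^{k+1}$ is supported in a
fixed interval, then
\begin{equation}\label{HS}
 f(x)=\int_{\C}\frac{\varphi(z)}{z-x}\,d^2z,\qquad
 |\varphi(z)|\le C\|f\|_{C^{k+1}}|\Im z|^k,
\end{equation}
with $\varphi$ supported in a fixed compact subset of $\{|\Im z|\le1\}$.

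\begin{lem}\label{bounds}
We have $\sum_jc_j\le C$. For $0<\eta\le1$, in Euclidean norms,
\begin{equation}\label{PQ}
 \|\bP(z)\|\,\|\bQ(z)\|\le C\eta^{-3},\qquad
 \Big|\E\Tr(z-M)^{-1}-\frac{P_0'(z)}{P_0(z)}\Big|\le C\eta^{-4}.
\end{equation}
\end{lem}

\begin{proof}
Lemmas \ref{tails} and \ref{var}, and \eqref{HS} with $k=1$, give
$\Var\Tr M\le C$. Since $\Pi^t\bq=(q_0,0,\dots,0)$, we get from \eqref{CD}
\[
 \Cov(\Tr f(M),\Tr M)=\iint f(x)(x-y)K(x,y)K(y,x)\,dx\,dy=\int fP_0q_0 .
\]
The choice $f(x)=x$ gives $\sum c_j=\Var\Tr M$. The choice $f(x)=1/(z-x)$ gives
$|P_0Q_0-1|\le C/\eta$ by Cauchy--Schwarz. With Lemma \ref{zeros}(b) and
\eqref{cauchy} this proves the first bound. The second follows in the same way
from
\[
 s=\bQ\bP'=\frac{P_0'}{P_0}-P_0Q_0\sum_{j=1}^nc_j
 \Big(\frac{P_j}{P_0}\Big)'\frac{Q_j}{Q_0}.\qedhere
\]
\end{proof}

\section{The differential equation}\label{secode}

Let $U$ be a disk of radius at most $1$ centered at $x_*$, such that $V$ is
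analytic and bounded by $C$ on the disk of twice the radius. For $z\in U\cup\R$
put $D(z,u)=(V'(z)-V'(u))/(z-u)$ and
\begin{equation}\label{defA}
 \cA(z)=\diag(V'(z),a_1,\dots,a_n)+\int D(z,u)\bP(u)\bq(u)\,du,\qquad
 \cB(z)=V'(z)-\cA(z).
\end{equation}
We let $A$ act on $\cP$ by $AP_j=a_jP_j$.

\begin{lem}\label{lax}
We have $\bP'=n\cB\bP$ on $U$ and $\bQ'=-n\bQ\cB$ on $U\setminus\R$. The
integral in \eqref{defA} has trace norm at most $C$ for $z\in U$.
\end{lem}

\begin{proof}
The symmetry of second divided differences and \eqref{CD} give
\begin{align}
 \frac{\cB(z)-\cB(x)}{z-x}\,\bP(x)&=\int K(x,u)D(z,u)\bP(u)\,du,\label{dd1}\\
 \bq(y)\,\frac{\cA(z)-\cA(y)}{z-y}&=\int\bq(u)D(z,u)K(u,y)\,du.\label{dd2}
\end{align}
Integration by parts against the $w_j$ shows that for $\deg f\le n$,
\begin{equation}\label{ibp}
 \tfrac1nf'=\Pi(V'f)-A\Pi f .
\end{equation}
Moreover $\Pi(V'f)(x)=V'(x)\Pi f(x)-\int D(x,u)f(u)\bq(u)\,du\,\bP(x)$. Taking
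$f=P_j$ gives the equation for $\bP$. Taking $f=K(\cdot,y)$ and using
$w_j'=n(a_j-V')w_j$ gives
\[
 \tfrac1n(\partial_x+\partial_y)K=(V'(x)-V'(y))K
 -\int\bq(u)D(x,u)K(u,y)\,du\,\bP(x).
\]
We multiply by $x-y$ and use \eqref{dd2} to get
\[
 \tfrac1n(\partial_x+\partial_y)\big(\bq(y)\bP(x)\big)
 =\bq(y)(\cB(x)-\cB(y))\bP(x).
\]
The $P_j$ are linearly independent, so $\bq'=-n\bq\cB$. By \eqref{dd2} and
$\Pi1=1$ we have $\int\bq(y)\frac{\cB(z)-\cB(y)}{z-y}dy=0$. Hence $\bQ$ satisfies
the same equation.

By orthogonality, the Cauchy transform of $\bP\bq$ is
$\bP(z)\bQ(z)-\diag(1,0,\dots,0)$. By \eqref{PQ} its trace norm is at most
$C|\Im z|^{-3}$. Split $D(z,\cdot)$ by a smooth cutoff. The compactly supported
part is bounded in $C^4$ and is handled by \eqref{HS} with $k=3$. The rest is
handled by Lemma \ref{tails}.
\end{proof}

The spectral curve is the zero set of
\[
 \cD_n(z,\xi)=\frac{\det(\xi-\cA(z))}{\det(\xi-A)} .
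\]
We compare it with the mixed trace
\begin{equation}\label{defF}
 F_n(z,\xi)=1-\frac1n\E\Tr\big[(z-M)^{-1}(\xi-A)^{-1}\big]
 =1-\iint\frac{d\pi_n(x,a)}{(z-x)(\xi-a)} .
\end{equation}
Here $\pi_n$ is a probability measure whose marginals are the mean eigenvalue
distribution of $M$ and $\nu_A$.

\begin{lem}\label{mixed}
For $z\in U\setminus\R$ and large $\xi$,
\[
 F_n(z,\xi)=\cD_n(z,\xi)\,\bQ(z)(\xi-\cA(z))^{-1}\bP(z).
\]
\end{lem}

\begin{proof}
Morozov's formula, proved in \cite{BeE} and put in the following form in
\cite{Ey}, says that conditionally on the eigenvalues $x_i$ of $M$, the mean of
$1-\frac1n\Tr[(z-M)^{-1}(\xi-A)^{-1}]$ is
\[
 \det\Big[\Big(1-\frac1{n(z-x_i)(\xi-a_j)}\Big)e^{nx_ia_j}\Big]\Big/
 \det\big[e^{nx_ia_j}\big].
\]
Andr\'eief's identity then gives $F_n=\det(\xi-A-\frac1n\cR_z)/\det(\xi-A)$.

Identify a row vector $v$ with the polynomial $f=v\bP$. By \eqref{dd1} and Lemma
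\ref{lax}, right multiplication by $\cA(z)$ becomes the operator
\begin{equation}\label{hatA}
 \widehat\cA f=V'(z)f-\tfrac1nf'+(x-z)\Pi(D(z,\cdot)f).
\end{equation}
For $f\in\cP$, \eqref{ibp} and \eqref{defR} give
\[
 \widehat\cA\big((x-z)f\big)=(x-z)Af-\tfrac1nf
 =(x-z)\big(A+\tfrac1n\cR_z\big)f-\tfrac1nf(z)E(x,z).
\]
So in the decomposition $\C E(\cdot,z)\oplus(x-z)\cP$, the second diagonal block
of $\widehat\cA$ is $A+\frac1n\cR_z$. The first diagonal entry of
$(\xi-\widehat\cA)^{-1}$ is $\bQ(z)(\xi-\cA(z))^{-1}\bP(z)$. Cramer's rule
completes the proof.
\end{proof}

\section{The spectral curve near the cusp}\label{seccurve}

In this section and the next we assume (H1) and (H3), and that the mean
eigenvalue distribution of $M$ tends to a measure $\mu$ with the behavior in
(H2). Put $\xi_\mu(z)=V'(z)-\int(z-x)^{-1}d\mu(x)$. A direct integration gives
\begin{equation}\label{ximu}
 \xi_\mu(x_*+i\eta)=\xi_*+i\gamma^{4/3}\eta^{1/3}(1+o(1))
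 \qquad\text{as }\eta\downarrow0 .
\end{equation}
Fix a compact set $S\subset\R\setminus\{\xi_*\}$ that contains the spectrum of
$A_n$ for large $n$.

For any matrix $T$, both $|\det(1+T)|$ and $\|\det(1+T)(1+T)^{-1}\|$ are at most
$e^{\|T\|_1}$. By Lemma \ref{lax}, $\cA(z)-\diag(a_1,a_1,a_2,\dots,a_n)$ has
bounded trace norm. Hence
\begin{equation}\label{resolvent}
 |\cD_n(z,\xi)|\le C,\qquad
 \|(\xi-\cA(z))^{-1}\|\le\frac C{|\cD_n(z,\xi)|}
\end{equation}
for $z\in U$ and $\xi$ in a compact subset of $\C\setminus S$.

\begin{prop}\label{curve}
For large $n$, on a fixed neighborhood of $(x_*,\xi_*)$,
\[
 \cD_n(z,\xi)=d_n(z,\xi)\,(z-X_n(\xi)),\qquad c\le|d_n|\le C .
\]
The functions $X_n$ are analytic and real for real $\xi$, and they converge
uniformly to a function
\[
 X(\xi)=x_*-\gamma^{-4}(\xi-\xi_*)^3+O((\xi-\xi_*)^4)
\]
that is determined by $V$ and $\mu$.
\end{prop}

\begin{proof}
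Take any subsequence along which $\cD_n\to\cD$ on $U\times(\C\setminus S)$ and
$\pi_n\to\pi$. Let $F$ be the limit of $F_n$. Put
\[
 \xi_P=V_n'-\frac{P_0'}{nP_0},\qquad \xi_Q=V_n'+\frac{Q_0'}{nQ_0}.
\]
Lemmas \ref{zeros}(b) and \ref{lax} and \eqref{cauchy} give
\begin{equation}\label{approx}
 \|(\cA-\xi_P)\bP\|\le\frac{\|\bP\|}{n\eta},\qquad
 \|\bQ(\cA-\xi_Q)\|\le\frac{\|\bQ\|}{n\eta}.
\end{equation}
By \eqref{PQ} and $\bQ\bP=1$, both $\xi_P(z)$ and $\xi_Q(z)$ tend to
$\xi_\mu(z)$ for fixed $z\in U\cap\C_+$. Lemma \ref{mixed} then yields
\begin{equation}\label{factor}
 \cD(z,\xi)=(\xi-\xi_\mu(z))F(z,\xi)
\end{equation}
for large $\xi$. By analytic continuation and conjugation this holds for all
$z\in U\setminus\R$ and $\xi\notin S$.

Let $z=x_*+i\eta$ and $y=\int\eta|z-x|^{-2}d\mu(x)$. By \eqref{defF},
$(F(z,\xi)-F(\bar z,\xi))/(2iy)$ is the Cauchy transform, in $\xi$, of a
probability measure on $S$. We have $\Im\xi_\mu(z)\sim y$ and $\eta=o(y)$ as
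$\eta\downarrow0$. So by \eqref{factor} this quotient tends to
$\cD(x_*,\xi)/(\xi-\xi_*)^2$. Therefore
\[
 \cD(x_*,\xi)=(\xi-\xi_*)^2m(\xi),\qquad
 m(\xi)=\int_S\frac{d\sigma(a)}{\xi-a},
\]
with a probability measure $\sigma$. In particular $m'(\xi_*)\le-c$.

Now insert \eqref{ximu} in $\cD(z,\xi_\mu(z))=0$. The terms of order
$\eta^{2/3}$ give $m(\xi_*)=0$. Those of order $\eta$ give
$\partial_z\cD(x_*,\xi_*)=\gamma^4m'(\xi_*)$.

As the subsequence was arbitrary, $\cD_n(x_*,\xi_*)\to0$ and
$|\partial_z\cD_n(x_*,\xi_*)|\ge c$ for large $n$. The implicit function theorem
and \eqref{resolvent} give the factorization. Every limit $X$ of the $X_n$
satisfies $X(\xi_\mu(z))=z$ for $z=x_*+i\eta$ with small $\eta$. This determines
$X$, and gives its expansion by \eqref{ximu}.
\end{proof}

Fix a disk $\Omega$ around $\xi_*$ so small that on its closure the
factorization holds, $X'''$ is close to $-6\gamma^{-4}$, and
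$|X'|\sup_U|V''|<1/2$. Then shrink $U$ so that for $z\in U$ and large $n$ the
equation $X_n(\xi)=z$ has exactly three roots in $\Omega$, and $|X_n-z|\ge c$ on
$\partial\Omega$. These disks and constants depend only on $C_0$, $S$, $\mu$ and
the data in (H1). Define real numbers $\alpha_n\to\xi_*$, $x_n\to x_*$ and
$\tau_n\to0$ by
\begin{equation}\label{defxn}
 X_n''(\alpha_n)=0,\qquad x_n=X_n(\alpha_n),\qquad \tau_n=X_n'(\alpha_n).
\end{equation}

\begin{lem}\label{trap}
There is $C_1$ such that for large $n$ and all $z\in U$ with $\eta\ge C_1/n$,
\[
 \xi_P(z),\ \xi_Q(z)\in\Omega,\qquad |X_n(\xi_P(z))-z|\le\frac C{n\eta}.
\]
\end{lem}

\begin{proof}
By \eqref{resolvent} and \eqref{approx}, the inequality holds whenever
$\xi_P(z)\in\overline\Omega$. For large $C_1$ it prevents $\xi_P$ from meeting
$\partial\Omega$ on the connected set in question. At a fixed point
$x_*+i\eta$ with small $\eta$ we have $\xi_P\to\xi_\mu\in\Omega$. The argument
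for $\xi_Q$ is the same.
\end{proof}

\section{Local analysis at the cusp}\label{seclocal}

\begin{prop}\label{local}
If $\gamma^2\sqrt n\,\tau_n\to b$, then \eqref{limit} holds.
\end{prop}

The proof occupies this section. It is enough to show that every subsequence has
a further subsequence with the limit \eqref{limit}, so we pass to subsequences
freely. We write
\[
 z=x_n+\frac\zeta{\gamma n^{3/4}},\qquad \ep=\gamma n^{-1/4},\qquad
 \frac1n\frac d{dz}=\ep\frac d{d\zeta}.
\]

\subsection{Reduction to a $3\times3$ system}
We use the usual block reduction at a turning point \cite{Wa}, with bounds that
do not depend on the dimension. Let $\Theta(z)$ be the Riesz projection of
$\cA(z)$ for the disk $\Omega$. It has rank three. By \eqref{resolvent} it is
analytic and bounded on $U$. By the maximum principle,
$(\xi-\cA(z))^{-1}(1-\Theta(z))$ is bounded for $\xi\in\Omega$. So \eqref{approx}
and Lemma \ref{trap} give, for $\eta\ge C_1/n$,
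\begin{equation}\label{perp}
 \|(1-\Theta)\bP\|\le\frac C{n\eta}\|\bP\|,\qquad
 \|\bQ(1-\Theta)\|\le\frac C{n\eta}\|\bQ\| .
\end{equation}

On a smaller disk, again called $U$, the matrix
$\Theta(z)\Theta(x_*)+(1-\Theta(z))(1-\Theta(x_*))$ is close to the identity and
intertwines $\Theta(x_*)$ with $\Theta(z)$. Choosing orthonormal bases in the
range and the kernel of $\Theta(x_*)$, we get an analytic matrix $H(z)$ with
\[
 H^{-1}(\alpha_n-\cA)H=\cN_1\oplus\cN_2,\qquad
 \|H\|+\|H^{-1}\|+\|H'\|+\|\cN_2^{-1}\|\le C .
\]
Here $\cN_1$ is $3\times3$, and we may assume that it converges. We have
\begin{equation}\label{weier}
 X_n(\alpha_n-\lambda)-z=u_n(z,\lambda)\det(\lambda-\cN_1(z)),
\end{equation}
where $u_n^{\pm1}$ are analytic and bounded, and $u_n(x_*,0)\to\gamma^{-4}$.

The limit of $\cN_1$ is nilpotent at $x_*$, and its determinant has a simple zero
there. So it has rank two at $x_*$, and there is a row vector $v$ such that
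$v,v\cN_1,v\cN_1^2$ are uniformly independent near $x_*$. After shrinking $U$ and
modifying $H$ we may therefore assume
\[
 \cN_1=\begin{pmatrix}0&1&0\\0&0&1\\k_0&k_1&k_2\end{pmatrix}.
\]
The left side of \eqref{weier} is $x_n-z-\tau_n\lambda+O(\lambda^3)$. Comparing
coefficients gives, for bounded $\zeta$,
\begin{equation}\label{ks}
 k_0=\ep^3(\zeta+o(1)),\qquad k_1=\ep^2(b+o(1)),\qquad k_2=O(\ep^2).
\end{equation}

\subsection{Convergence to the Pearcey equation}
Define functions of $\zeta$ by
\begin{align*}
 \Phi&=\beta_n^{-1}e^{-n(V_n-\alpha_nz)}\bP
 =H\,(\phi_1,\ep\phi_2,\ep^2\phi_3,\phi^\perp)^t,\\
 \Psi&=\tilde\beta_n^{-1}e^{n(V_n-\alpha_nz)}\bQ
 =(\ep^2\psi_1,\ep\psi_2,\psi_3,\psi^\perp)\,H^{-1}.
\end{align*}
We consider $\Psi$ on $\overline{\C_+}$, with boundary values on $\R$. Put
$\phi=(\phi_1,\phi_2,\phi_3)^t$ and $\psi=(\psi_1,\psi_2,\psi_3)$. By
\eqref{perp} these do not vanish at $\zeta=i$, and we choose
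$\beta_n,\tilde\beta_n>0$ so that $\|\phi(i)\|=\|\psi(i)\|=1$.

The change of basis adds the term $-\frac1nH^{-1}H'=O(\ep^4)$ to the coefficient
of the differential equation. By Lemma \ref{lax} and \eqref{ks}, for bounded
$\zeta$,
\begin{align}
 \phi'&=(L+o(1))\phi+O(\ep\|\phi^\perp\|),\qquad
 \psi'=-\psi(L+o(1))+O(\ep\|\psi^\perp\|),\label{small}\\
 \ep(\phi^\perp)'&=\cN_2\phi^\perp+O\big(\ep^4(\|\phi\|+\|\phi^\perp\|)\big),
 \qquad L=\begin{pmatrix}0&1&0\\0&0&1\\\zeta&b&0\end{pmatrix}.\label{big}
\end{align}

If $C_2$ is large and $\eta\ge C_2/n$, then \eqref{perp} gives
$\|\phi^\perp\|\le\|\phi\|$ and $\|\psi^\perp\|\le\|\psi\|$. By Gronwall's
inequality, $\phi,\psi,\Phi,\Psi$ are bounded there for bounded $\zeta$. Since
$\|\cA\|\le C$, the norms of $\Phi$ and $\Psi$ change by a bounded factor across
the strip $0\le\eta\le C_2/n$. Also $\Phi(\bar\zeta)=\overline{\Phi(\zeta)}$.
Thus $\phi^\perp$ is locally bounded on $\C$ and $\psi^\perp$ on
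$\overline{\C_+}$. By \eqref{small} the same holds for $\phi$ and $\psi$.

Four applications of \eqref{big} and Cauchy's estimate give
$\phi^\perp=O(\ep^4)$. On compact subsets of $\C_+$ we have $\psi^\perp=O(\ep)$
by \eqref{perp}. Along a subsequence, locally uniformly on $\C$ and on
$\overline{\C_+}$ respectively,
\[
 \phi\to(f,f',f'')^t,\qquad \psi\to(g''-bg,-g',g),
\]
where $f,g$ are non-zero solutions of
\[
 f'''=\zeta f+bf',\qquad g'''=-\zeta g+bg' .
\]

\subsection{Selection of the solutions}
On compact subsets of $\C$ and of $\C_+$ respectively, $\Phi=f\mathbf u+o(1)$ and
$\Psi=g\mathbf v+o(1)$. The vectors $\mathbf u,\mathbf v$ do not depend on
$\zeta$, and their norms lie between $c$ and $C$. We apply Lemma \ref{zeros}(a)
to each component and sum. In the limit this gives, on $\C_+$,
\[
 \Im(f'\bar f)\le0,\qquad \Im(g'\bar g)\ge-|g|^2/\Im\zeta .
\]
We also have $|f(\bar\zeta)|=|f(\zeta)|$.

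The function $s=f'/f$ has $\Im s\le0$, so it has no poles in $\C_+$. By
Nevanlinna's representation, $|s'|\le|s|/\Im\zeta$ and
$|s''|\le2|s|/(\Im\zeta)^2$. It satisfies
\[
 s^3+3ss'+s''=\zeta+bs .
\]
Hence $s^3\sim\zeta$ on each ray $\arg\zeta=\vartheta\in(0,\pi)$, and the sign of
$\Im s$ forces $s\sim e^{-2\pi i/3}\zeta^{1/3}$. Thus
\[
 \log|f|=\tfrac34|\zeta|^{4/3}\big(\cos\tfrac{4\vartheta-2\pi}3+o(1)\big).
\]
So $f$ decays on the rays $\vartheta=\pi/16,\,15\pi/16$ and on their conjugates.
It is entire of order at most $4/3$, so it is bounded on $\R$ by the
Phragm\'en--Lindel\"of principle. Its Fourier transform is then a distribution
that solves a regular first order equation. It follows that $f$ is a multiple of
$p$.

Next let $s=-g'/g$, so that $s^3-3ss'+s''=\zeta+bs$. On $\Im\zeta>1$ we have
$\Im(s-i)\le0$. The same argument gives $s(iy)\sim-iy^{1/3}$, so $g(iy)\to0$ as
$y\to+\infty$. By the standard asymptotics at an irregular singular point, the
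equation for $g$ has one decaying and two exponentially growing basic solutions
on this ray, and its bounded solutions form a one-dimensional space. Hence $g$
is a multiple of the bounded solution
\[
 q_+(\zeta)=\frac1i\int_{\Sigma_+}e^{\frac14t^4+\frac b2t^2+it\zeta}\,dt,
\]
where $\Sigma_+$ is the right half of $\Sigma$. By \cite[Lemma 10.2]{BK3},
\begin{equation}\label{pairing}
 pq_+''-p'q_+'+p''q_+-bpq_+=1 .
\end{equation}
The substitution $t\mapsto-\bar t$ shows that $q_+-\overline{q_+}=-2\pi iq$ on
$\R$.

\subsection{The limit of the kernel}
Let $z,w$ correspond to $\zeta\in\C$ and $\omega\in\overline{\C_+}$. By
\eqref{defE},
\[
 e^{-n(V_n(z)-\alpha_nz)}E(z,w)e^{n(V_n(w)-\alpha_nw)}
 =\beta_n\tilde\beta_n\ep^2\big(\psi(\omega)\phi(\zeta)+O(\ep^2)\big).
\]
The left side equals $1$ when $\zeta=\omega$. In view of \eqref{pairing}, this
fixes the normalization, and the left side tends locally uniformly to
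\[
 p(\zeta)q_+''(\omega)-p'(\zeta)q_+'(\omega)+p''(\zeta)q_+(\omega)
 -bp(\zeta)q_+(\omega).
\]
For real $w$,
\[
 E(z,w+i0)-\overline{E(\bar z,w+i0)}=-2\pi i(z-w)K_n(z,w).
\]
This proves \eqref{limit} with both sides multiplied by $x-y$, locally uniformly
for complex $x$ and real $y$. The maximum principle in $x$ removes that factor.
Proposition \ref{local} is proved.

\section{Proof of Theorem \ref{main}}\label{secproof}

It remains to compare $\tau_n$ with $b_n$. Let $d$ denote the L\'evy distance.

\begin{prop}\label{rate}
Let $V$ satisfy \eqref{adm}, and let $\nu$ be a probability measure on
$[-C_0,C_0]$. There is a probability measure $\mu_{V,\nu}$ on $[-C,C]$ such that
for every $n\times n$ source with $\|A\|\le C_0$, and $0<\eta\le1$,
\[
 \Big|\frac1n\E\Tr(z-M)^{-1}-\int\frac{d\mu_{V,\nu}(x)}{z-x}\Big|
 \le C\eta^{-4}\big(d(\nu_A,\nu)+n^{-\frac12-\frac1{150}}\big).
\]
The constant $C$ depends only on $C_0$.
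\end{prop}

The proof is in Appendix \ref{app}. It uses only Sections \ref{secmop} and
\ref{secvar}.

We replace $A_n$ by a matrix with simple spectrum, so close to it that
$\nu_{A_n}$ moves by less than $1/n$ and $K_n$ changes by less than $e^{-n^2}$
near $x_*$. We keep the original $\mu_n$. By Proposition \ref{rate}, Sections
\ref{seccurve} and \ref{seclocal} apply.

\subsection{The shape of $\mu_n$}
Section \ref{seccurve} also applies to small perturbations of the sources
$A_n\otimes I_{k_n}$, with potential $V_n$. This is so for every choice of the
integers $k_n$, with the same disks and constants. Its conclusions therefore hold
for large $n$ uniformly in $k$. Let $k\to\infty$ with $n$ fixed. Montel's theorem
and Lemma \ref{trap} give analytic functions $Y_n\to X$ on $\overline\Omega$ with
\[
 Y_n(\xi_{\mu_n}(z))=z\quad\text{for }z\in U\cap\C_+,\qquad
 \xi_{\mu_n}(z)=V_n'(z)-\int\frac{d\mu_n(x)}{z-x}\in\overline\Omega .
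\]
Define $\alpha_n^\circ,x_n^\circ,\tau_n^\circ$ from $Y_n$ as in \eqref{defxn}.
Let $I\subset U$ be a closed real interval around $x_*$. Then $\xi_{\mu_n}$
extends continuously to $I$, where $\mu_n$ has the density
$\pi^{-1}\Im\xi_{\mu_n}$.

On $\Omega\cap\R$ the function $Y_n'$ is strictly concave, with maximum
$\tau_n^\circ$. If $\tau_n^\circ\ge0$ and $x$ lies between the two critical
values of $Y_n$, then all three roots of $Y_n(\xi)=x$ are real and the density
vanishes. For all other $x\in I$ there is one real root, with $Y_n'<0$, and a
non-real pair. If $\xi_{\mu_n}(x)$ were the real root, this would hold on an
interval, and there $\xi_{\mu_n}'=1/Y_n'<-|V_n''|$. But $\xi_{\mu_n}'\ge V_n''$
off the support of $\mu_n$. So the density is positive at these points.

If $\tau_n^\circ\ge0$, Taylor expansion of $Y_n$ at $\alpha_n^\circ$ gives
\[
 l_n=4\gamma^2(\tau_n^\circ/3)^{3/2}(1+o(1)).
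\]
Suppose $\tau_n^\circ<0$. For $v>0$, the number $Y_n(u+iv)$ is real exactly when
\[
 0=\frac{\Im Y_n(u+iv)}v=Y_n'(u)-\frac16Y_n'''(u)v^2+O(v^4).
\]
Since $Y_n'(u)\le\tau_n^\circ$, with equality at $\alpha_n^\circ$, the smallest
such $v=\pi m_n$ satisfies $v^2=-\gamma^4\tau_n^\circ(1+o(1))$. In both cases
\eqref{bn} becomes
\begin{equation}\label{btau}
 b_n=\gamma^2\sqrt n\,\tau_n^\circ(1+o(1)).
\end{equation}

\subsection{Comparison of the two curves}
By \eqref{btau}, $\tau_n^\circ=O(n^{-1/2})$. Put $r=n^{-1/4200}$, and take
$\xi=\alpha_n^\circ+iy$ with $r\le y\le2r$. Then
\[
 z:=Y_n(\xi)=x_n^\circ+i\gamma^{-4}y^3(1+o(1)).
\]
The other two preimages of $z$ have imaginary part $-\frac y2(1+o(1))$, whereas
$\Im\xi_{\mu_n}(z)\ge\Im V_n'(z)\ge-Cy^3$. Hence $\xi_{\mu_n}(z)=\xi$.

By Proposition \ref{rate} and \eqref{PQ},
$|\xi_P(z)-\xi|\le Cr^{-12}n^{-1/2-1/150}$. By Lemma \ref{trap},
$|X_n(\xi)-Y_n(\xi)|$ obeys the same bound. Replace $X_n-Y_n$ by its Taylor
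polynomial at $\alpha_n^\circ$ of degree $4200$, at a cost $O(1/n)$. All norms on
polynomials of this fixed degree in $y/r$ are equivalent, so
\[
 (X_n-Y_n)^{(j)}(\alpha_n^\circ)=O(r^{-14}n^{-1/2-1/150})
 =O(n^{-1/2-1/300}),\qquad j=0,1,2 .
\]
Since $|X_n'''|\ge c$, the differences $\alpha_n-\alpha_n^\circ$,
$x_n-x_n^\circ$ and $\tau_n-\tau_n^\circ$ are all $O(n^{-1/2-1/300})$. With
\eqref{btau} this gives $\gamma^2\sqrt n\,\tau_n\to b$. Proposition \ref{local}
now proves \eqref{limit}.

\subsection{Parts (a) and (b)}
Suppose that (H3) fails in case (a). Along a subsequence the eigenvalues of
$A_n$ tend to $a=\xi_*$ and to some $a'$. For a spectral projection $J$ of $A_n$
and $G=(z-M)^{-1}$, integration by parts in \eqref{model} gives
\[
 n\,\E\Tr[J(V_n'(M)-A_n)G]=\E[\Tr(JG)\Tr G].
\]
Lemma \ref{var} holds for multiple eigenvalues by continuity. Along a further
subsequence we therefore obtain
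\[
 (\xi_\mu-a)g_1=f_1,\qquad(\xi_\mu-a')g_2=f_2,\qquad g_1+g_2=V'-\xi_\mu .
\]
Here $g_1,g_2$ are Cauchy transforms of positive measures with sum $\mu$. The
functions $f_1,f_2$ are limits of $\frac1n\E\Tr[JD(z,M)]$, so they are real
analytic near $x_*$.

Since $g_1(x_*+i\eta)$ is bounded, $f_1(x_*)=0$. For almost every $x$ near $x_*$,
\[
 0\le-\Im g_1(x+i0)=\pi\rho(x)f_1(x)/|\xi_\mu(x+i0)-a|^2 .
\]
So $f_1$ vanishes at $x_*$ to at least second order, and
$g_1(x_*+i\eta)=O(\eta^{5/3})$. Put $t=\xi_\mu(x_*+i\eta)-\xi_*$. The equation
for $g_2$ now reads $t^2+c't=O(\eta)$ with a constant $c'$. This contradicts
\eqref{ximu} and proves (a).

In case (b) we have $\xi_*=0$, and we choose the perturbation of $A_n$ to be
symmetric. The reflection $x\mapsto-x$ in \eqref{hatA} shows that $\cA(-z)$ is
similar to $-\cA(z)$. So $X_n$ is odd, and $x_n=\alpha_n=0$. The proof of Theorem
\ref{main} is complete.

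For $V=x^2/2$ and the symmetric source $\pm a$, Pastur's equation gives
$Y_n(\xi)=\xi+\xi/(\xi^2-a^2)$. Thus $\gamma=1$ and $\tau_n^\circ=1-a^{-2}$. For
$a=1+b/(2\sqrt n)$ we get $b_n\to b$, in agreement with \cite{BK3}.

\appendix
\section{Proof of Proposition \ref{rate}}\label{app}

We compare the free energies for two matrix sizes $N,N'\ge n$, where $n$ is
large. The comparison is a finite $N$ form of Matytsin's variational problem
\cite{GZ,Ma}. The optimal path for size $N$ is smoothed and then used as a trial
path for size $N'$. We write $g_A(z)=\frac1N\E\Tr(z-M)^{-1}$ for the model with
an $N\times N$ source $A$.

\subsection{Dependence on the source}
\begin{lem}\label{lip}
If $A,A'$ have size $N$ and norm at most $C$, then
\[
 |g_A(z)-g_{A'}(z)|\le C\eta^{-4}\big(d(\nu_A,\nu_{A'})+1/N\big).
\]
\end{lem}

\begin{proof}
Let $F_A$ be the normalized counting function of the zeros of $P_0$.
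Differentiating the orthogonality relations gives
$\partial P_0/\partial a_j=-Nc_jP_j$. By Lemma \ref{zeros}(b), each zero
increases with $a_j$, and their sum increases at rate $Nc_j$. So for $t>0$ the
function $F_A-F_{A+t}$ is non-negative, and its integral is at most $Ct$ by Lemma
\ref{bounds}. An arbitrary change of one $a_j$ changes $F_A$ by at most $1/N$,
since the zeros interlace those of $P_j$ before and after. By continuity these
facts extend to multiple eigenvalues.

Let $t=d(\nu_A,\nu_{A'})$ and $k=\lceil Nt\rceil$. The ordered eigenvalues
satisfy $a_j'\le a_{j+k}+t$, where we set $a_j=C$ for $j>N$. Hence
$F_A-F_{A'}\le k/N+(F_A-F_{A+t})$, and the same holds with $A,A'$ exchanged.
Integrate against $|z-x|^{-2}$ and use \eqref{PQ}.
\end{proof}

\subsection{Entropy and kinetic energy}
Let $p$ be a unitarily invariant probability density on $N\times N$ Hermitian
matrices with finite second moment. Let $\varpi$ be the symmetric joint density
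of its eigenvalues, and $\rho$ their mean density, of mass one. With $\Delta$ the
Vandermonde determinant, put
\begin{gather*}
 \cS(p)=\frac1{N^2}\int\varpi\log\frac{\Delta^2}{N!(2\pi)^N\varpi},\qquad
 \cI(p)=\frac1{N^3}\int|\nabla\sqrt p|^2,\\
 \cE(\rho)=\iint\log|x-y|\,\rho(x)\rho(y)\,dx\,dy .
\end{gather*}
Gradients refer to the scalar product $\Tr XY$. Up to a constant depending on
$N$, $\cS$ equals $-N^{-2}\int p\log p$. The radial part of the Laplacian is
$\Delta^{-1}\nabla^2\Delta$. Hence $N^3\cI(p)$ is the Dirichlet integral of the
antisymmetric function $\operatorname{sgn}(\Delta)\sqrt\varpi$ on $\R^N$.

Conversely, let $\rho$ be a probability density with quantile function $T$. Let
$p_N[\rho]$ be the invariant law with eigenvalues $T(\theta_j)$, where
$\theta_j\in(0,1)$ and the $e^{2\pi i\theta_j}$ are the eigenvalues of a Haar
unitary matrix (the CUE). Its mean density is $\rho$. This is the trial state of
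March and Young \cite{MY}.

\begin{lem}\label{entropy}
{\rm(a)} $\cS(p)\le\cE(\rho)$.

{\rm(b)} Let $J\ge1$. Suppose either that $|\rho'|\le J\rho$ and
$\int e^{|x|}\rho\le C$, or that $\rho\le N^2$ is supported on at most $J$
subintervals of $[-C,C]$ and is constant on each. Then
\[
 \cS(p_N[\rho])\ge\cE(\rho)-CJN^{-2}\log^2N .
\]
\end{lem}

\begin{proof}
(a) Put $\omega(x)=2/(1+x^2)$. The Cayley transform carries the CUE to the
density $\Delta^2\prod\omega(x_j)^N/(N!(2\pi)^N)$. The relative entropy of
$\varpi$ with respect to it is $h=-N^2(\cS+\int\rho\log\omega)$.

For a real trigonometric polynomial $f$ with mean zero, the Toeplitz determinants
$\E_{\rm CUE}\,e^{\Tr f}$ increase with $N$ to $\exp\sum_{k\ge1}k|\hat f_k|^2$
\cite[Chapter 6]{Si}. Thus $h\ge\E_\varpi\Tr f-\sum_{k\ge1}k|\hat f_k|^2$. Let
$\hat\rho_k$ be the Fourier coefficients of the image of $\rho$ on the circle.
Optimizing over $f$ gives
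\[
 h\ge N^2\sum_{k\ge1}\frac{|\hat\rho_k|^2}k
 =-N^2\Big(\cE(\rho)+\int\rho\log\omega\Big).
\]

(b) The two-point function of the $\theta_j$ is $N^2-k_N(\theta-\theta')$, where
$k_N(s)=\sin^2(\pi Ns)/\sin^2(\pi s)$ has integral $N$. It follows that
\[
 N^2(\cE-\cS)=2\int_0^1k_N(s)\int_0^{1-s}
 \Big[\log\frac{(x'-x)\sqrt{\rho(x)\rho(x')}}s+\log\frac{\pi s}{\sin\pi s}\Big]
 d\theta\,ds,
\]
with $x=T(\theta)$ and $x'=T(\theta+s)$. Put $s'=\min(s,1-s)$.

In the first case, $s=\int_x^{x'}\rho$ shows that the first logarithm is at most
$J(x'-x)$. The exponential moment gives $\int(x'-x)d\theta\le Cs'\log(e/s')$. In
the second case the first logarithm vanishes outside a set of $\theta$ of measure
at most $Js'$, and it is at most $\log(CN^2/s)$.

In both cases the inner integral is at most $CJs'\log(eN/s')$. Since
$k_N(s)\le\min(N^2,1/s'^2)$, the claim follows.
\end{proof}

Let $G_\ell(x)=(4\ell)^{-1}(1+|x|/\ell)e^{-|x|/\ell}$. This is the kernel of
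$(1-\ell^2\partial^2)^{-2}$. It is a probability density with variance $4\ell^2$,
and $|G_\ell^{(j)}|\le\ell^{-j}G_\ell$ for $j=1,2$, while
$|G_\ell'''|\le2\ell^{-3}G_\ell$.

The next lemma rests on a kinetic energy inequality with the semiclassical
constant and a gradient error. See \cite{Nam} for another such inequality, and
\cite{FH} for a related change of variables.

\begin{lem}\label{kinetic}
Let $p$ have size $N$ and mean density $\rho$, and put $r=G_\ell*\rho$. For
$N,N'\ge n$ and $\lambda>0$,
\[
 \cI(p_{N'}[r])-\cI(p)\le\frac C{(n\ell)^2}
 \Big[\Big(\int_{\{r<\lambda\}}r\Big)^{1/3}+\frac1{n\ell\lambda}\Big].
\]
\end{lem}

\begin{proof}
Put $\omega=(\ell^2r'^2+\ell^4r''^2)^{1/2}/r\le\sqrt2$, and
$\Gamma_j=\int r^j\omega^2$ for $j=1,3$. The antisymmetric function attached to
$p_{N'}[r]$ is the Slater determinant of the orthonormal functions
$\sqrt r\exp(2\pi ik\int_{-\infty}^xr)$, where
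$k=-\frac{N'-1}2,\dots,\frac{N'-1}2$. Hence
\begin{equation}\label{upper}
 \cI(p_{N'}[r])\le\frac{\pi^2}3\int r^3+\frac{\Gamma_1}{4(n\ell)^2}.
\end{equation}

For the lower bound, let $\theta'(x)=k(x)=\pi Nr(x)$ and $\sigma=k^{-1/2}$. Write
$f\in C_c^\infty$ as $f=\sigma\cdot(F\circ\theta)$. Integration by parts and
Plancherel's theorem give
\begin{align*}
 \int|f'|^2+\Big(\frac{\sigma''}\sigma-k^2\Big)|f|^2\,dx
 &=\int(|F'|^2-|F|^2)\,d\theta\\
 &\ge-\int_{-1}^1(1-s^2)\Big|\int fk^{3/2}e^{-is\theta}dx\Big|^2\frac{ds}{2\pi}.
\end{align*}
The inequality extends to $f\in H^1$. By antisymmetry, the one-particle density
matrix of $\operatorname{sgn}(\Delta)\sqrt\varpi$ has eigenvalues in $[0,1]$. Its
diagonal is $N\rho$. We sum over its eigenfunctions, weighted by the eigenvalues,
and use Bessel's inequality. Since $|\sigma''/\sigma|\le C\omega/\ell^2$, the
result is
\[
 \cI(p)\ge\pi^2\int\rho r^2-\frac{2\pi^2}3\int r^3
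 -\frac C{(n\ell)^2}\int\rho\,\omega .
\]

From $\rho=(1-\ell^2\partial^2)^2r$ we get
\[
 \int\rho r^2=\int r^3+4\ell^2\int rr'^2+2\ell^4\int rr''^2
 \ge\int r^3+2\Gamma_3 .
\]
The function $\omega$ is bounded and has Lipschitz constant $C/\ell$. So
$\omega^3\le C\,G_\ell*\omega^2$, and H\"older's inequality gives
$\int\rho\,\omega\le C\Gamma_1^{1/3}$. With \eqref{upper} and $\Gamma_1\le2$ we
obtain
\[
 \cI(p_{N'}[r])-\cI(p)\le C(n\ell)^{-2}\Gamma_1^{1/3}-\Gamma_3 .
\]
Insert $\Gamma_1\le2\int_{\{r<\lambda\}}r+\Gamma_3/\lambda^2$ and maximize over
$\Gamma_3$.
\end{proof}

\subsection{The free energy}
Let $W$ be a $C^5$ function with bounded derivatives and
$\|W\|_{C^2(\R)}\le C$. Let $B_t$ be standard Brownian motion on Hermitian
matrices, and put
\[
 u_N(t,X)=N^{-2}\log\E\exp\big(-N\Tr W(X+N^{-1/2}B_{1-t})\big).
\]
Then $u_N(0,A)$ is the free energy of \eqref{model} for $V=x^2/2+W$, relative to
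$W=0$. It solves $\partial_tu+\frac1{2N}\nabla^2u+\frac N2|\nabla u|^2=0$. The
matrix $N\nabla u$ has operator norm at most $\|W'\|_\infty$.

Let $p_t$, $0\le t\le1$, be a curve of invariant densities with velocity field
$v$. Then
\begin{align*}
 \frac d{dt}\int u\,p
 &=\int\Big[\nabla u\cdot\Big(v+\frac{\nabla\log p}{2N}\Big)
 -\frac N2|\nabla u|^2\Big]p\\
 &\le\frac1{2N}\int\Big|v+\frac{\nabla\log p}{2N}\Big|^2p .
\end{align*}
Expanding the square and integrating in $t$ gives the well-known inequality
\begin{equation}\label{action}
 \int u_N(0,\cdot)\,p_0\ge-\int W\rho_1+\frac{\cS(p_1)-\cS(p_0)}2
 -\frac12\int_0^1\big(|\dot p_t|^2+\cI(p_t)\big)dt,
\end{equation}
see \cite{CGP}. Here $|\dot p_t|$ is the speed in the quadratic Wasserstein
metric for the norm $(N^{-1}\Tr X^2)^{1/2}$. The chain rule for the entropy used
here is valid for absolutely continuous curves on which $\cS(p_0)$ and the last
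integral are finite \cite[Sections 10.1 and 10.4]{AGS}. Equality holds for the
law of the diffusion
\begin{equation}\label{sde}
 dX_t=N\nabla u_N(t,X_t)\,dt+N^{-1/2}dB_t .
\end{equation}
Its drift is bounded, so the last integral is finite if $\cS(p_0)$ is \cite{Fo}.

Set
\[
 \kappa=\tfrac1{144},\qquad J=\lceil n^{1/2+\kappa}\rceil,\qquad t_0=n^{-4},
 \qquad \ell(t)=n^{-1/2-\kappa}\sqrt{t+t_0}.
\]
Round $\nu$ to a measure $\nu'=\sum_am_a\delta_a$ on the grid
$J^{-1}\mathbb Z\cap[-C_0-1,C_0+1]$. Let $\rho_0$ be the density that spreads
each mass $m_a$ uniformly over $[a,a+\sqrt{m_at_0}]$. Define
\[
 \bar u_N(W)=\int u_N(0,\cdot)\,p_N[\rho_0].
\]

\begin{lem}\label{free}
For $N,N'\ge n$ we have
$|\bar u_N(W)-\bar u_{N'}(W)|\le C\delta_n$, where
$\delta_n=n^{-1-2\kappa}\log n$.
\end{lem}

\begin{proof}
Let $p_t$ be the law of \eqref{sde} with $p_0=p_N[\rho_0]$, and let $\rho_t$ be
its mean density. Put $r_t=G_{\ell(t)}*\rho_t$ and $\tilde p_t=p_{N'}[r_t]$. We
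compare the equality \eqref{action} for $p_t$ with the inequality for
$\tilde p_t$, term by term.

\emph{End points.} Coupling through the same $\theta_j$ gives
$\int u_{N'}(0,\cdot)\tilde p_0=\bar u_{N'}+O(\ell(0))$. Also
$\int W(r_1-\rho_1)=O(\ell(1)^2)$. Both errors are $O(\delta_n)$.

\emph{Speed.} The same coupling gives $|\dot{\tilde p}_t|\le|\dot r_t|$. Adding
an independent centered variable gives
$|\dot r_t|^2\le|\dot\rho_t|^2+4\dot\ell^2$. The Hoffman--Wielandt inequality
gives $|\dot\rho_t|\le|\dot p_t|$. Finally $\int_0^1\dot\ell^2dt\le C\delta_n$.

\emph{Entropy.} The functional $\cE$ is concave and translation invariant, so
$\cE(r_1)\ge\cE(\rho_1)$. Lemma \ref{entropy} gives
\[
 \cS(\tilde p_1)\ge\cS(p_1)-C\delta_n,\qquad
 \cS(\tilde p_0)-\cS(p_0)\le\cE(r_0)-\cE(\rho_0)+C\delta_n .
\]
We estimate $\cE(r_0)-\cE(\rho_0)$, writing $\ell=\ell(0)$. By Jensen's
inequality, smoothing raises $\log|x-y|$ by at most $4\ell^2/(x-y)^2$. So pairs
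from different intervals contribute $O(\ell^2J^2)=O(n^{-4})$. By the Fourier
representation of $\cE$, an interval of length $w=\sqrt{m_at_0}$ contributes at
most
\[
 Cm_a^2\int_0^\infty\min(1,(kw)^{-2})\min(1,(k\ell)^2)\frac{dk}k
 \le Cm_a\frac{\ell^2}{t_0}\log n .
\]
The sum over $a$ is $O(\delta_n)$.

\emph{Kinetic energy.} We claim that for each $t$, all of the mass of $r_t$
except $O(1/n)$ lies in a set of Lebesgue measure at most
\begin{equation}\label{size}
 Cn^{3/8+\kappa}\sqrt{t+t_0}.
\end{equation}
For $t\ge n^{-3/4}$ a fixed interval will do. Let $t\le n^{-3/4}$, and put
$h=n^{-1/4}$ and $m(a)=h+\nu'([a-h,a+h])$.

Let $A'$ be $X_0$ with its eigenvalues rounded down to the grid, and put
$Y=X_t-A'$. Let $\Pi_a$ be the spectral projection of $A'$ for $[a-h,a+h]$. The
number of $\theta_j$ in an interval is a sum of independent Bernoulli variables
with variance $O(\log N)$. So with probability $1-O(1/N)$,
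\begin{equation}\label{cue}
 \text{all these numbers are within $N^{1/4}$ of their means.}
\end{equation}
Then $\Pi_a$ has rank at most $Nm(a)$. We use the standard tail bound for the
norm of a GUE matrix and the bound on the drift. With probability $1-O(1/N)$
they give, for all grid points $a$,
\[
 \|Y\|\le C\sqrt{t+t_0},\qquad \|\Pi_aY\Pi_a\|\le C\sqrt{(t+t_0)m(a)} .
\]

Suppose that the $j$th eigenvalue of $A'$ is $a$. Take a unit vector $v$ in the
spectral subspace $A'\ge a$, and put $y=\|(1-\Pi_a)v\|$. Then
\begin{align*}
 \langle v,(X_t-a)v\rangle&\ge-\|\Pi_aY\Pi_a\|-2\|Y\|y+(h-\|Y\|)y^2\\
 &\ge-\|\Pi_aY\Pi_a\|-\frac{\|Y\|^2}{h-\|Y\|}.
\end{align*}
There is a symmetric bound on the subspace $A'\le a$. Since $t+t_0\le2h^3$, the
min-max principle places the $j$th eigenvalue of $X_t$ within
$C\sqrt{(t+t_0)m(a)}$ of $a$. This radius exceeds $n^{1/4}\ell(t)$, so doubling
it accounts for the convolution with $G_{\ell(t)}$. By Cauchy--Schwarz,
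$\sum_a\sqrt{m(a)}\le CJ\sqrt h$. This proves the claim.

Apply Lemma \ref{kinetic} with $\lambda=n^{4\kappa}/(n\ell(t))$. By
\eqref{size}, $\int_{\{r_t<\lambda\}}r_t\le Cn^{6\kappa-1/8}=Cn^{-12\kappa}$.
Hence
\[
 \cI(\tilde p_t)-\cI(p_t)\le\frac{Cn^{-4\kappa}}{(n\ell(t))^2}
 =\frac{Cn^{-1-2\kappa}}{t+t_0},
\]
and the integral over $t$ is $O(\delta_n)$.

Altogether $\bar u_{N'}\ge\bar u_N-C\delta_n$. Now exchange $N$ and $N'$.
\end{proof}

\subsection{Completion of the proof}
By Lemma \ref{tails} we may replace $V$ by $\chi V+(1-\chi)x^2/2$, where $\chi$
is a smooth cutoff equal to $1$ on a large fixed interval. This changes $g_A$ by
$O(e^{-cN}/\eta)$. Then $W=V-x^2/2$ has compact support.

Let $f(x)$ be the real or imaginary part of $\eta^3/(z-x)$, so that
$\|f\|_{C^2}\le C$. For $|s|\le1$ put
\[
 e(s)=\bar u_N(W+sf)-\bar u_{N'}(W+sf).
\]
Then $|e|\le C\delta_n$ by Lemma \ref{free}. The second derivative of
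$\bar u_N(W+sf)$ is an average of variances of $\Tr f(M)$, so $|e''|\le C$ by
Lemma \ref{var}. Consequently $|e'(0)|\le C\sqrt{\delta_n}$.

The first derivative of $\bar u_N(W+sf)$ at $0$ is the average of
$-\frac1N\E\Tr f(M)$ over a random source with law $p_N[\rho_0]$. On the event
\eqref{cue}, the spectral distribution of this source is within L\'evy distance
$Cn^{-1/2-\kappa}$ of $\nu$. By Lemma \ref{lip}, for any sources $A,A'$ of sizes
$N,N'\ge n$,
\[
 |g_A(z)-g_{A'}(z)|\le C\eta^{-4}
 \big(d(\nu_A,\nu)+d(\nu_{A'},\nu)+n^{-1/2-\kappa}\sqrt{\log n}\,\big).
\]
So $g_{A'}$ has a limit as $N'\to\infty$ and $\nu_{A'}\to\nu$. By Lemma
\ref{tails} the limit is the Cauchy transform of a probability measure
$\mu_{V,\nu}$ on $[-R,R]$. Taking $N=n$ and $N'\to\infty$ proves Proposition
\ref{rate}.

\end{document}
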